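\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Theorem}{Theorem}
\newtheorem*{Main}{Theorem}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wl}{\omega_{\log}}
\newcommand{\bA}{\mathsf A}
\newcommand{\bT}{\mathsf T}
\newcommand{\ee}{\mathsf e}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\LL}{\mathbb L}

\title{3d mirror symmetry of the cotangent bundle of the full flag variety in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

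\begin{document}
\maketitle

\begin{abstract}
Dinkins proved 3d mirror symmetry for the vertex functions of the cotangent bundle of the full flag variety, which count quasimaps from $\mathbb P^1$. We extend the symmetry to quasimaps from families of pointed nodal curves of any genus, twisted by arbitrary line bundles. The counts are rational functions, and they are preserved when the equivariant and K\"ahler parameters are exchanged. At a marked point, the stable envelope of a permutation is exchanged with that of its inverse. The identity holds in the integral $K$-theory of the base, for example of the stack $\overline{\mathcal M}_{g,m}$. As a corollary, we obtain functional equations in the K\"ahler parameters.
\end{abstract}

\section{Introduction}

3d mirror symmetry predicts that the curve counts of two dual varieties $X$ and $X^!$ agree once the equivariant parameters of each are identified with the K\"ahler parameters of the other. We prove this prediction in every genus for $X=T^*Fl$, the cotangent bundle of the variety of full flags in $\mathbb C^n$. This variety is its own dual \cite{RSVZ}.

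The usual form of the prediction concerns the \textit{vertex function}, an equivariant count of quasimaps from $\mathbb P^1$ \cite{Ok}. Aganagic and Okounkov \cite{AO} proposed that the elliptic stable envelope takes the vertex functions of $X$ to those of $X^!$. Smirnov and Zhou proved this for hypertoric varieties \cite{SZ}, Dinkins for $T^*Fl$ \cite{D}, and Botta and Dinkins for all bow varieties of finite type $A$ \cite{BD}. Koroteev and Zeitlin \cite{KZ} matched the quantum $K$-theory rings. All of these results are in genus zero. For a fixed curve of higher genus, the corresponding equality of twisted indices has been studied in physics \cite{CK,BFK}.

The full enumerative theory takes as input a family $C\to B$ of nodal curves with marked points $p_1,\dots,p_m$. The parameters become line bundles on $C$: the equivariant bundles $u_1,\dots,u_n,\hbar$ and the K\"ahler bundles $\zeta_1,\dots,\zeta_n$. Given $K$-theory classes $\gamma_i$ on $X$, quasimaps relative to the marked points define a series $Z(\gamma_1,\dots,\gamma_m)$ with coefficients in the localized $K$-theory of $B$. Let $Z^!$ be the same count for the line bundles
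\begin{equation}\label{kappa}
u_j^!=\zeta_j,\qquad \zeta^!_j=u_j,\qquad \hbar^!=\wl\otimes\hbar^{-1},
\end{equation}
where $\wl$ is the logarithmic dualizing sheaf. Let $S_v$, $v\in\mathfrak S_n$, be the $K$-theoretic stable basis of Definition \ref{stab}.

\begin{Main}[Theorem \ref{main}]
For all permutations $v_1,\dots,v_m$,
$$
Z(S_{v_1},\dots,S_{v_m})=\prod_{i=1}^m(-\hbar|_{p_i})^{\ell(v_i)}\;Z^!(S_{v_1^{-1}},\dots,S_{v_m^{-1}}),
$$
and both sides are expansions of a rational function with an explicit denominator.
\end{Main}

There is no restriction on the genus or on the degrees of the line bundles, and we do not pass to rational coefficients or to coarse moduli spaces. For $B=\overline{\mathcal M}_{g,m}$ this is an identity between the counts of stable quasimaps of \cite{CKM}. We treat only the full flag variety and make no claim for other bow varieties.

The proof has two parts. In Section \ref{loc} we express every count through two local ones: the vertex function and the capping operator. The shape of this formula follows Givental \cite{Gi}, and its vertex term is a version in families of Okounkov's factorization lemma \cite[\S5.3]{Ok}. In Section \ref{qde} we show that both local counts are mirror symmetric. For the vertex function this is a formal counterpart of the theorem of \cite{D}, and we deduce it from \cite{NS}. For the capping operator we use the bispectral quantum KZ equations of van Meer and Stokman \cite{MS}. That the capping operator solves quantum KZ equations is due to Okounkov \cite{Ok}; we give a direct proof in our normalization.

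\section{Description of the quasimap counts}

\subsection{Definitions}
We view $Fl$ as the variety of chains of surjections $W=\cV_n\to\dots\to\cV_1$ with $\operatorname{rk}\cV_i=i$. The torus $\bA$ acts on $W$ with weights $u_1,\dots,u_n$. Put
$$
\cE_j=\det\cV_j/\det\cV_{j-1},\qquad P=\sum_{i=1}^{n-1}\cV_i^\vee\otimes(\cV_{i+1}-\cV_i).
$$
The polarization $P$ is the class of the cotangent bundle of $Fl$. We also regard it as a complex in degrees $0$ and $1$.

Let $a_i=u_{i+1}/u_i$ and $z_i=\zeta_{i+1}/\zeta_i$. For a positive root $\alpha=(i<j)$ write $a^\alpha=u_j/u_i$. The fixed points are the permutations $w$, with $\cE_j|_w=u_{w(j)}$. Let $I(w)$ be the set of $(i<j)$ with $w^{-1}(i)>w^{-1}(j)$. Then
$$
P|_w=\sum_{\alpha\notin I(w)}a^\alpha+\sum_{\alpha\in I(w)}a^{-\alpha},\qquad
a^{I(w)}:=\prod_{\alpha\in I(w)}a^\alpha=\prod_j(u_j/u_{w(j)})^j .
$$

\subsection{Stable envelopes}
Let $H$ be the Hecke algebra of $\mathfrak S_n$, with $(h_i-1)(h_i+\hbar)=0$ and standard basis $h_v$. The group $\mathfrak S_n$ acts on $K_\bA(Fl)$ by $(s_i\gamma)|_w=s_i(\gamma|_{s_iw})$. The algebra $H$ acts on $K_\bA(Fl)[\hbar^{\pm1}]$ by the left Demazure--Lusztig operators
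\begin{equation}\label{DL}
h_i=\frac{(\hbar-a_i)s_i+1-\hbar}{1-a_i}.
\end{equation}

\begin{Definition}\label{stab}
Let $S_v=h_v[\cO_1]$, where $\cO_1$ is the structure sheaf of the fixed point $w=1$.
\end{Definition}

Up to normalization, these are $K$-theoretic stable envelopes of $X$, see \cite{AMSS,MNS}. We use only the definition. Induction on length shows that $S_v|_w=0$ unless $w\le v$, and that
\begin{equation}\label{diag}
S_w|_w=\prod_{\alpha\notin I(w)}(1-a^\alpha)\prod_{\alpha\in I(w)}(1-\hbar a^{-\alpha}).
\end{equation}

\subsection{Families and coefficients}
A \textit{family} is a flat projective family $\pi:C\to B$ of nodal curves with disjoint marked sections in the smooth locus. We assume that $B$ is a smooth Deligne--Mumford quotient of a quasi-projective variety, and that the smoothing parameters of the nodes are locally part of a coordinate system on $B$. An additional torus may act on all the data, and then $K$-theory is equivariant. Examples are the universal curve over $\overline{\mathcal M}_{g,m}$ and any smooth family over such a base. We write $\Sigma$ for the marked divisor, $\omega$ for the dualizing sheaf, and $\wl=\omega(\Sigma)$.

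Fix line bundles $u_j,\zeta_j,\hbar$ on $C$. A torus $\bT\supset\bA$ of rank $2n+1$ scales them, and we denote its characters by the same letters. We use the Deligne pairing $\langle\ ,\ \rangle$. With $\lambda=\det R\pi_*$, it satisfies $\langle\cL,\cL'\rangle=\lambda(\cL\cL')\lambda(\cO)/\lambda(\cL)\lambda(\cL')$.

Give the $a_i$ and $z_i$ positive real degrees that are linearly independent over $\mathbb Q$. We work with series in $a^{\pm1},z^{\pm1}$ that have finitely many terms below any given degree, multiplied by monomials in $u,\zeta$. The coefficients lie in the total ring of fractions of $K(B)[\hbar^{\pm1}]$. Let $\Exp(\xi)=1/\Lambda_{-1}(\xi)$. If $\xi$ has a weight of negative degree, it is expanded using
\begin{equation}\label{expdual}
\Exp(\xi)=(-1)^{\operatorname{rk}\xi}\det(\xi^\vee)\Exp(\xi^\vee).
\end{equation}

For a finite \'etale cover $N\to B$ and $\xi\in K(N)$, we write $\bigotimes_{x\in N}\xi_x\in K(B)$ for the tensor induction of $\xi$. It is computed from a $\mathbb Z/2$-graded representative with the Koszul sign rule, and depends only on the class $\xi$, cf.\ \cite{At}. It is multiplicative, satisfies the K\"unneth formula, and sends $\Exp(\xi)$ to $\Exp(\sum_x\xi_x)$. For a line bundle, $\bigotimes_x(-\cL_x)=(-1)^{|N|}\det\bigoplus_x\cL_x$.

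\subsection{Quasimaps}
An \textit{expansion} of $C$ inserts chains of rational curves at some nodes and marked points. A \textit{quasimap} is an expansion together with vector bundles $\cV_i$ of rank $i$ and maps
$$
W=\textstyle\bigoplus_j u_j\to\cV_{n-1}\to\dots\to\cV_1 .
$$
The maps must be surjective away from finitely many smooth unmarked points, and $\sum_i\deg\cV_i$ must be positive on each inserted component. In each degree, quasimaps form a Deligne--Mumford stack $f:\mathcal Q\to B$ that is proper over $B$. It has a perfect obstruction theory $R\pi_*P^\vee$ relative to the smooth stack of expansions, see \cite{CKM} and \cite[\S\S4.3, 6.4, 6.5]{Ok}.

Choose a two-term resolution $\cN\to\cN'$ of $R\pi_*(\hbar\otimes\End W)$ by vector bundles on $B$, weight by weight.

\begin{Lemma}\label{den}
On $\mathcal Q$, the class $\Lambda_{-1}(\cN)\Exp(R\pi_*\hbar P)$ is $\Lambda_{-1}$ of a vector bundle.
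\end{Lemma}
\begin{proof}
The moment map $P\to\End W$ gives a morphism $R\pi_*\hbar P\to\cN$. The differential of $P$ is generically surjective on each fibre, so $H^2(\hbar P)=0$. The moment map is generically injective on its kernel, so $H^0(\hbar P)$ injects into the fibre of $\cN$. Hence the cone is a vector bundle.
\end{proof}

\begin{Definition}\label{Z}
For $\gamma_i\in K_\bA(Fl)[\hbar^{\pm1}]$, summing over all degrees, put
$$
Z(\gamma_1,\dots,\gamma_m)=Rf_*\Big(\cO^{\rm vir}\otimes\mathcal K\otimes\Exp(R\pi_*\hbar P)\otimes\bigotimes_i\operatorname{ev}_i^*\gamma_i\Big),
$$
where
$$
\mathcal K=\bigotimes_{j=1}^n\langle\zeta_j,\cE_j\rangle^{-1}\langle\hbar/\wl,\cE_j/u_j\rangle^{j}.
$$
\end{Definition}

The weight of $\mathcal K$ contains $\prod z_i^{\deg\cV_i}$, so $Z$ is a series in $z$. It is the symmetrized count of quasimaps to $X$ from \cite{Ok}, with the cotangent fibres twisted by $\hbar$, after localization to the zero section. We have absorbed the square roots into the $\zeta_j$, the insertions, and a line bundle on $B$.

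\subsection{The dual variety}
The dual variety $X^!$ is a second copy of $X$ with the line bundles (\ref{kappa}). A superscript $!$ means that an object is built from these bundles. This includes the classes $S_v$ inserted in $Z^!$. Thus $!$ exchanges $a$ and $z$. Note that $\hbar^!=\hbar^{-1}$ at a marked point.

\section{Localization}\label{loc}

\subsection{Vertex functions and capping operators}
Consider $\mathbb P^1$ with cotangent weight $q$ at $0$, and quasimaps that take the value $w$ at $\infty$. Their count, divided by its degree zero term, is the \textit{vertex function}
$$
V_w=\sum_{d}\prod_{i}(qz_i/\hbar)^{\sum_jd_{ij}}\,\Exp\frac{(\hbar-q)(P_{w,d}-P|_w)}{1-q}.
$$
Here $d_{ij}\ge d_{i+1,j}$, $d_{nj}=0$, and $P_{w,d}$ is $P$ evaluated at $\cV_i=\sum_{j\le i}u_{w(j)}q^{-d_{ij}}$. This is the series of \cite{D}, up to the numbering of the $u_j$ and the rescaling of $z_i$ by $q/\hbar$. With $\varphi(x)=\prod_{k\ge0}(1-q^kx)$, put
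$$
\Phi_w=\prod_{x\in P|_w}\frac{\varphi(qx)}{\varphi(\hbar x)},\qquad
\overline\Phi_w=\prod_{\alpha\notin I(w)}\frac{\varphi(qa^\alpha)}{\varphi(\hbar a^\alpha)}\prod_{\alpha\in I(w)}\frac{\varphi(qa^\alpha/\hbar)}{\varphi(a^\alpha)},
$$
and $\overline V_w=\overline\Phi_wV_w$.

Now mark the point $0$ and insert $S_v$ there. The resulting count is the \textit{capping operator} $J_{v,w}=S_v|_w+O(z)$, with K\"ahler weights $z_i/\hbar$. Put $\overline J_{v,w}=a^{I(w)}\overline\Phi_wJ_{v,w}$.

Write $u_w=(u_{w(1)},\dots,u_{w(n)})$ and $\mathbb O=\mathbb Q(u,\hbar)[q^{\pm1}][[z]]$. The next lemma is standard, cf.\ \cite[\S7]{Ok}.

\begin{Lemma}\label{cap}
(a) The coefficients of positive powers of $z$ in $J$ are rational in $q$, regular at $q=0$, and vanish at $q=\infty$.

(b) For $\mu\in\mathbb Z^n$, let $V^\mu$ be the row vector with entries $u_w^\mu\,a^{-I(w)}V_w(q^\mu\zeta)$. Then $V^\mu J^{-1}$ has entries in $\mathbb O$.
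\end{Lemma}
\begin{proof}
(a) The variable $q$ enters only through the factor $1/(1-q\LL)$ that smooths the node at $0$. Here $\LL$ is a cotangent line on the inserted chain.

(b) Up to a monomial in $u$, $V^\mu$ is the vertex function with descendant $\prod_j\cE_j|_0^{\mu_j+j}$ and K\"ahler weights $z_i/\hbar$. Count quasimaps from $\mathbb P^1$ with these weights, with $\infty$ marked, and with either this descendant or a marked point at $0$. Localization gives $V^\mu\eta J(q^{-1})^T$ and $J\eta J(q^{-1})^T$, where $\eta$ is diagonal and invertible. Both have entries in $\mathbb O$ by Lemma \ref{den} with $\cN=\hbar\End W$. The second is invertible at $z=0$, where it does not depend on $q$. Their ratio is $V^\mu J^{-1}$.
\end{proof}

\subsection{Generically constant quasimaps}
In this subsection $C$ may be disconnected and $\Sigma$ may be unordered. An $\bA$-fixed quasimap that equals $w$ generically on every component has the form
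$$
\cV_i=\bigoplus_{j\le i}u_{w(j)}\Big(\sum_{k>i}\Theta_{jk}\Big),
$$
where $\Theta_{jk}$, $j<k$, are effective divisors in the smooth unmarked locus. These quasimaps form a smooth stack $\mathcal H_w(C)$. The invariant part of $P$ is $-\sum\cO_{\Theta_{jk}}$, so the fixed obstruction theory is the tangent bundle. By virtual localization \cite{GP,Qu}, the contribution of $\mathcal H_w(C)$ is
\begin{equation}\label{Zcirc}
Z^\circ_w(C)=Rf_*\big(\mathcal K\otimes\Exp R\pi_*(\hbar P-\omega P^{\rm mov})\big).
\end{equation}

\begin{Proposition}\label{exp}
There is a series $\cG_w(q)\in\mathbb Z[q^{\pm1},\hbar^{\pm1}][[a,z]]$ with $\overline V_w=\Exp\big(\cG_w(q)/(1-q)\big)$. For every family,
$$
Z^\circ_w(C)=Z_w(C)\otimes\bigotimes_{x\in\Sigma}b_w|_x,
$$
where $\epsilon=(-1)^{\deg\hbar}\lambda(\cO)/\lambda(\hbar)$ and
\begin{align*}
Z_w(C)&=\epsilon^{\ell(w)}\bigotimes_j\langle\zeta_j,u_{w(j)}\rangle^{-1}\otimes\Exp\big(R\pi_*\cG_w(\wl)\big),\\
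b_w&=\prod_{\alpha\notin I(w)}\frac1{1-a^\alpha}\prod_{\alpha\in I(w)}\frac{a^\alpha}{1-a^\alpha/\hbar}.
\end{align*}
\end{Proposition}
\begin{proof}
\textit{Step 1: reduction to jets.} Let $\Xi$ be a finite set coloured by the pairs $(j,k)$. Let $C^{[\Xi]}$ be the stack of expansions with smooth unmarked points $x_i$, $i\in\Xi$, which may coincide and which meet every inserted component. The pushforward from the corresponding component of $\mathcal H_w(C)$ is the $\Aut\Xi$-invariant part of the pushforward from $C^{[\Xi]}$.

Let $\mathcal F_\Xi$ be the integrand of (\ref{Zcirc}) divided by its value in degree zero. It is built, by determinants and $\Exp$, from bundles $\pi_*(\cL(D)/\cL(D'))$. Here $D'\le D$ are integer combinations of the $x_i$, and $\cL$ is a monomial in $u_j,\zeta_j,\hbar,\omega$. Each moving weight occurs with total rank zero, so $\mathcal F_\Xi$ is a power series in $a$.

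These bundles depend only on a finite neighbourhood of the points. So, for $r$ large, $\mathcal F_\Xi$ is pulled back from the following stack $\mathfrak J$. It classifies finite schemes with sections $x_i$ that are locally isomorphic to $\{\prod_i(x-x_i)^r=0\}\subset\mathbb A^1$, together with line bundles $u_j,\zeta_j,\hbar$. The choices of a coordinate and of trivializations form an open subset of a vector bundle. Hence $\mathfrak J$ is a smooth Artin stack with atlas $\mathbb A^\Xi$, and $C^{[\Xi]}\to\mathfrak J$ is smooth.

\textit{Step 2: expansion along diagonals.} The stack $\mathfrak J$ has one point for each set partition $\Pi$ of $\Xi$. Its automorphism group is a unipotent extension of $(\mathbb C^\times_q\times\bT)^\Pi$, and its closure is a smooth diagonal $\Delta_\Pi$. We claim that there are classes $g_\Xi\in R(\mathbb C_q^\times\times\bT\times\Aut\Xi)[[a]]$ such that, equivariantly for $\Aut\Xi$,
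\begin{equation}\label{cluster}
\mathcal F_\Xi=\sum_\Pi(\Delta_\Pi)_*\bigotimes_{b\in\Pi}g_b .
\end{equation}
Here $g_b$ is evaluated on the cotangent line and the fibres of the line bundles at the point $x_b$.

We use induction on $|\Xi|$. Let $\delta$ be $\mathcal F_\Xi$ minus the terms with $|\Pi|>1$. On a stratum with more than one block, both sides of (\ref{cluster}) restrict to the tensor product of the corresponding classes for the blocks. So $\delta$ restricts to zero on that stratum. The conormal bundle of each stratum has positive weights under scaling of the coordinate, so its Euler class is not a zero divisor. Adding the strata one at a time, the localization sequence and the self-intersection formula show that $\delta$ vanishes on the complement of the small diagonal. Hence $\delta$ is a pushforward from the small diagonal, and this defines $g_\Xi$.

\textit{Step 3: pushforward.} The preimage of $\Delta_\Pi$ is $C^{[\Pi]}$. It is a resolution of the fibre power $C^\Pi$, whose singularities are toric and hence rational. The cotangent line at $x_b$ is the pullback of $\wl$. Put $g(q)=\sum_\Xi g_\Xi^{\Aut\Xi}$, summed over isomorphism classes of nonempty coloured sets. By (\ref{cluster}), the K\"unneth formula and the exponential formula,
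\begin{equation}\label{step3}
Z_w^\circ(C)=\mathcal K|_w\otimes\Exp R\pi_*\big((\hbar-\omega)P|_w+g(\wl)\big).
\end{equation}
The same computation on $\mathbb A^1$ gives $V_w=\Exp(g/(1-q))$. Thus
$$
\cG_w=g+\sum_{\alpha\notin I(w)}(\hbar-q)a^\alpha+\sum_{\alpha\in I(w)}(1-q/\hbar)a^\alpha .
$$

\textit{Step 4: duality.} For $\alpha\in I(w)$, Serre duality and (\ref{expdual}) give
$$
\Exp R\pi_*\big((\hbar-\omega)a^{-\alpha}\big)=\epsilon\,\langle\hbar/\omega,a^\alpha\rangle\Exp R\pi_*\big((1-\omega/\hbar)a^\alpha\big).
$$
Substitute this in (\ref{step3}). The line bundle $\mathcal K|_w$ contains $\langle\hbar/\wl,a^{I(w)}\rangle^{-1}$, which cancels these pairings up to $\bigotimes_{x\in\Sigma}a^{I(w)}|_x$. Finally, $R\pi_*(\omega\cL)=R\pi_*(\wl\cL)-\pi_*(\cL|_\Sigma)$ produces the denominators of $b_w$.
\end{proof}

\subsection{The sum over graphs}
Let $B'$ classify a point of $B$, a set $N$ of nodes of its fibre, and a labelling by permutations of the connected components of the normalization $C'$ at $N$. It is smooth, and $\iota:B'\to B$ is finite and unramified. We mark the branches of the nodes in $N$. Let $C'_w$ be the part of $C'$ labelled $w$.

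The cotangent lines $q_1,q_2$ at a node have structure group $(\mathbb C^\times)^2\rtimes\mathfrak S_2$. The fibre of $\omega$ at the node is the sign character $\sgn$.

\begin{Proposition}\label{graph}
There are series $L_{v,w}$ of virtual representations of $\mathbb C^\times_q\times\bT$, and $E_{ww'}$ of $(\mathbb C^\times)^2\times\bT$, with $E_{ww}$ extended to $((\mathbb C^\times)^2\rtimes\mathfrak S_2)\times\bT$, such that for every family
\begin{equation}\label{graphsum}
Z(S_{v_1},\dots,S_{v_m})=\iota_*\Big(\prod_wZ_w(C'_w)\otimes\bigotimes_{x\in N}E_x\otimes\bigotimes_iL_{v_i,w_i}|_{p_i}\Big).
\end{equation}
Here $w_i$ is the label at $p_i$, and $E_x$ is $E_{ww'}$ for the two labels at $x$.

Moreover, for any generic real degrees of the $a_i$, positive or not, the $a$-degrees of the monomials in the expansions of $Z$, $L$ and $E$ are bounded below.
\end{Proposition}
\begin{proof}
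An $\bA$-fixed quasimap is generically constant on every component of $C$. On an inserted component it is either generically constant, or a cover of an invariant curve ramified only at the two special points. Call components of the second kind \textit{moving}. The tangent weights of $Fl$ at a fixed point lie in an open half-space. So every node next to a moving component has a nonzero smoothing weight.

Let $N$ be the set of nodes of $C$ with a moving component above them. Above $x\in N$, cut out the longest subchain that begins and ends with a moving component. Above $p_i$, cut out the subchain from the first moving component to the marked point, if there is one. What remains is a point of $\prod_w\mathcal H_w(C'_w)$.

The fixed locus is therefore the fibre product over $B'$ of this stack and of stacks of fixed chains, one for each $x$ and each $p_i$. In each degree, a stack of chains is smooth and proper. It depends on the family only through the fibres of the line bundles and the ordering of the branches. Since $Fl$ is convex, the fixed obstruction theory is the tangent bundle.

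By the normalization sequence, the localized integrand is the product of three things: the integrand of (\ref{Zcirc}) for $C'$, a class on each stack of chains, and a factor $\Exp(\widetilde\LL_y\LL'_y)$ at each cut $y$. Here $\widetilde\LL_y$ is the cotangent line of the expansion of $C'$, and $\LL'_y$ is that of the chain. The invariant part of $R\pi_*\hbar P$ is minus a vector bundle, so no denominators in $\hbar$ occur.

We now replace $\widetilde\LL_y$ by the cotangent line $\LL_y$ of $C'$. We have $\widetilde\LL_y=\LL_y(\mathcal D_y)$, where $\mathcal D_y$ is the normal crossing divisor on which $C'$ is expanded at $y$. Let $\jmath_r$ be the map from the stack on which $r$ nodes of that expansion are chosen. These nodes are linearly ordered, so $\cO_{\mathcal D_y}=\sum_{r\ge1}(-1)^{r-1}\jmath_{r*}\cO$. For a Laurent polynomial $\phi$, this gives
$$
\phi(\widetilde\LL_y)=\phi(\LL_y)+\sum_{r\ge1}(-1)^{r-1}\jmath_{r*}\frac{\phi(\widetilde\LL_y)-\phi(\LL_y)}{1-\LL_y/\widetilde\LL_y}.
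$$
The source of $\jmath_r$ is the product of $\prod_w\mathcal H_w(C'_w)$ with $r$ stacks of generically constant chains. The integrand factors accordingly, and $\widetilde\LL_y$ comes from the last of these chains.

The divisors $\mathcal D_y$ are transverse, and tensor induction depends only on $K$-theory classes. So we may make this substitution at all cuts at once, equivariantly for their permutations. Afterwards nothing couples $\mathcal H_w(C'_w)$ to the chains. The K\"unneth formula and Proposition \ref{exp} give (\ref{graphsum}), once the factors $b_w$ are absorbed into $E$ and $L$.

It remains to bound the degrees. By (\ref{expdual}), $\Exp$ of a class of one weight has degree at least $0$ if the rank is $0$ or $1$. In general its degree is bounded below in terms of the rank. This handles the smoothing factors. On $C'$, the weight spaces of $R\pi_*((\hbar-\omega)P^{\rm mov})$ have ranks independent of the degree of the quasimap. On a chain, $\hbar$ and $\wl$ are trivial. So these ranks vanish, apart from terms $P|_w$ and $\hbar P|_w$ at the two ends. The $\bA$-weights of $\mathcal K$ and of the insertions take finitely many values.
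\end{proof}

\subsection{Legs and edges}
Put
$$
\nu_w=\hbar^{\ell(w)}\Exp\big(-\sgn\cdot\,\cG_w(\sgn)\big).
$$
By the normalization sequence, $\nu_w$ is the ratio of $Z_w$ for a nodal curve to $Z_w$ for its normalization at one node. The matrix $L(q)=(L_{v,w})$ equals $(b_wS_v|_w)$ at $z=0$, so we can set $U(q)=L(1)^{-1}L(q)$.

\begin{Proposition}\label{edge}
We have
\begin{equation}\label{leg}
\overline J_{v,w}=\Exp\big(\cG_w(1)/(1-q)\big)\,L_{v,w}(q).
\end{equation}
The character of $E$ on the identity component satisfies
\begin{equation}\label{edge1}
\delta_{ww'}\nu_w+(1-q_1q_2)E_{ww'}=\sum_y\nu_y\,U_{y,w}(q_1)U_{y,w'}(q_2).
\end{equation}
On the other component, where $\sgn=-1$, it satisfies
\begin{equation}\label{edge2}
\nu_w+(1-q_1q_2)E_{ww}=\sum_y\nu_y\,U^{(2)}_{y,w}(q_1q_2),
\end{equation}
where $U^{(2)}$ is $U$ with $\hbar,a,z$ replaced by their squares.
\end{Proposition}
\begin{proof}
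The proof of Proposition \ref{graph} applies to quasimaps with prescribed values at points at infinity of a curve with a contracting torus action. The only change is that the terms of positive degree in (\ref{step3}) are pushed forward from the affine part.

On $(\mathbb A^1,0)$ the bundle $\wl$ is equivariantly trivial, so $b_wJ_{v,w}=\Exp(g(1)/(1-q))L_{v,w}$. The formula for $\cG_w-g$ turns this into (\ref{leg}).

Next take the family $x_1x_2=\tau$ with its action of $(\mathbb C^\times)^2\rtimes\mathfrak S_2$. Prescribe values $w,w'$ at the two ends and restrict to $\tau=0$. Then $\iota^*\iota_*$ is multiplication by $1-q_1q_2$. So (\ref{graphsum}), divided by the factors $Z_w$ and $Z_{w'}$ of the two marked branches, is the left side of (\ref{edge1}) or (\ref{edge2}).

We compute the same count by the degeneration formula \cite[\S6.5]{Ok}. In the stack of expansions, $\tau=0$ is a normal crossing divisor. Resolve its structure sheaf by those of the strata on which $r\ge1$ nodes are chosen, and cut at these nodes. This expresses the count as the integral over $Fl\times Fl$ of the two capping classes times a class $\Omega$. The class $\Omega$ is an alternating sum over sequences of $r-1$ chains, so it does not involve $q_1,q_2,w,w'$. The resolution is $\mathfrak S_2$-equivariant, with $\mathfrak S_2$ reversing the chains.

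On the identity component, the left side of (\ref{edge1}) therefore equals
$$
\sum_{v,v'}\Omega^{vv'}L_{v,w}(q_1)L_{v',w'}(q_2),
$$
with $\Omega^{vv'}$ independent of $q_1,q_2$. On the other component, only diagonal fixed points of $Fl\times Fl$ contribute. The trace of $(g_1,g_2)\cdot\text{flip}$ on a tensor square is the trace of $g_1g_2$. So the left side of (\ref{edge2}) equals $\sum_v\Omega^vL^{(2)}_{v,w}(q_1q_2)$, with $\Omega^v$ independent of $q_1,q_2$. In both cases, setting $q_1=q_2=1$ determines these coefficients and gives the stated formula.
\end{proof}

\section{Difference equations}\label{qde}

Let $\ee(x,y)=\exp(\sum_j\ln x_j\ln y_j/\ln q)$. Only its multipliers under $q$-shifts will matter. Write $c^\rho=(c,c^2,\dots,c^n)$ and $t=\hbar/q$. We will use the following fact:
\begin{equation}\label{mult}
\ee(u_w,t^{-\rho})\Phi_w\quad\text{and}\quad\ee(u,t^{-\rho})\overline\Phi_w\quad\text{have the same multipliers.}
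\end{equation}
Indeed, $x^{\log_qt}\varphi(q/x)/\varphi(\hbar/x)$ and $\varphi(x/t)/\varphi(x)$ are both multiplied by $(1-x)/(1-x/t)$ under $x\mapsto qx$.

\subsection{Vertex functions}
Consider the Macdonald operator
$$
D(\zeta,\hbar)=\sum_jA_j\,T_{\zeta_j}^{-1},\qquad A_j=\prod_{l\ne j}\frac{1-\hbar\zeta_l/\zeta_j}{1-\zeta_l/\zeta_j},\qquad T_x:x\mapsto qx .
$$

\begin{Theorem}[\cite{NS,BFS}]\label{NS}
The function $\ee(\zeta,\hbar^\rho u)V_1$ is an eigenfunction of $D(\zeta,\hbar)$ with eigenvalue $\hbar^{-1}\sum_ju_j^{-1}$. Moreover $\overline V_1(a,z,\hbar)=\overline V_1(z,a,q/\hbar)$.
\end{Theorem}

The second statement is also the case of the main theorem of \cite{D} in which the sum has one term.

At $z=0$, the operator $D$ acts on distinct monomials by distinct scalars. So a power series eigenfunction with a given prefactor is unique up to a factor independent of $z$.

\begin{Proposition}\label{Vmirror}
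For all $w$ we have $\cG_w(q;a,z,\hbar)=\cG_{w^{-1}}(q;z,a,q/\hbar)$.
\end{Proposition}
\begin{proof}
By Theorem \ref{NS}, $\ee(u,t^{-\rho}\zeta)\Phi_1V_1$ is an eigenfunction of $D(u,q/\hbar)$. At each order in $z$ this is an identity of rational functions of $u$. The operator is symmetric, so we may replace $u$ by $u_w$. By (\ref{mult}), $\ee(u,t^{-\rho}\zeta_{w^{-1}})\overline V_w$ is then an eigenfunction.

By the first statement of Theorem \ref{NS}, $\overline V_{w^{-1}}(z,a,q/\hbar)$ satisfies the same equation. So the ratio of the two series is independent of $a$. By symmetry it is independent of $z$. Both series start with $1$, so they are equal.
\end{proof}

\subsection{The bispectral quantum KZ equations}
Regard a vector $f=(f_v)_{v\in\mathfrak S_n}$ as a linear form on $H$ with $f_v=f(h_v)$. Let $c$ be the cycle $j\mapsto j+1$. Define
\begin{align*}
(R_i(x)f)(h)&=f\Big(\tfrac{(1-x)h_i+\hbar-1}{\hbar-x}\,h\Big),&(\Gamma f)_v&=\hbar^{j}\zeta_j^{-1}f_{c^{-1}v},\\
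(R'_i(x)f)(h)&=f\Big(h\,\tfrac{(1-x)h_i+\hbar-1}{\hbar x-1}\Big),&(\Gamma'f)_v&=(-\hbar)^{-n-1}\hbar^{k}u_k^{-1}f_{vc},
\end{align*}
where $j=v^{-1}(1)$ and $k=v(1)$. On vector-valued functions put
$$
(\sigma_if)(s_iu)=R_i(a_i)f(u),\qquad(\varpi f)(u)=\Gamma f(u_2,\dots,u_n,qu_1).
$$
Define $\sigma_i'$ and $\varpi'$ in the same way from $R'$, $\Gamma'$ and the variables $\zeta$. Since $\ell(vc)-\ell(v)=n+1-2v(1)$, the involution
$$
(\mathsf mf)_v(u,\zeta,\hbar)=(-\hbar)^{\ell(v)}f_{v^{-1}}(\zeta,u,\hbar^{-1})
$$
exchanges the primed and unprimed operators.

\begin{Lemma}[cf.\ \cite{MS}]\label{commute}
The operators $\sigma_i,\varpi$ and $\sigma'_i,\varpi'$ define two commuting actions of the extended affine symmetric group.
\end{Lemma}
\begin{proof}
The Hecke relations give $R_i(x)R_i(x^{-1})=1$ and the Yang--Baxter equation. The relations $\varpi\sigma_i=\sigma_{i+1}\varpi$ and $\varpi^2\sigma_{n-1}=\sigma_1\varpi^2$ follow from the definitions. Left and right multiplications commute, so $\sigma_i$ and $\sigma'_j$ commute.

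For $\varpi$ and $\sigma'_j$ we need $\Gamma(s_j\zeta)R'_j(z_j)=R'_j(z_j)\Gamma(\zeta)$. On the components $v,vs_j$ this is clear unless $v(j)$ or $v(j+1)$ equals $1$. If $v(j)=1$, then with $x=z_j$ it is the identity
$$
\begin{pmatrix}x^{-1}&0\\0&\hbar\end{pmatrix}\begin{pmatrix}(\hbar-1)x&\hbar(1-x)\\1-x&\hbar-1\end{pmatrix}
=\begin{pmatrix}\hbar-1&1-x\\\hbar(1-x)&(\hbar-1)x\end{pmatrix}\begin{pmatrix}1&0\\0&\hbar/x\end{pmatrix}.
$$
Conjugating by $\mathsf m$ treats $\varpi'$ and $\sigma_j$.

Finally, $\varpi\varpi'$ and $\varpi'\varpi$ both take $f_{c^{-1}vc}$ to the component $v$ with the same scalar. Apart from $(-\hbar)^{-n-1}$, it is $\hbar^{j+k-1}/(u_k\zeta_j)$ if $v(1)\neq1$, and $\hbar^{n+1}/(qu_1\zeta_1)$ if $v(1)=1$.
\end{proof}

A function is invariant under the primed translations exactly when, for $1\le r\le n$,
$$
f(\zeta_1/q,\dots,\zeta_r/q,\zeta_{r+1},\dots)=M'_rf,\qquad M'_r=(\Gamma')^r\prod_{j\le r<l}R'_\bullet(\zeta_l/\zeta_j).
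$$
The product follows a reduced word taking $\zeta$ to $(\zeta_{r+1},\dots,\zeta_n,\zeta_1,\dots,\zeta_r)$. The matrix $M'_r$ does not depend on $q$, and it is regular and invertible at $z=0$. The unprimed translations have matrices $M_r$ of the same form.

Let $S|_w$ be the vector $(S_v|_w)_v$, and let $\delta_v$ be the unit vectors. By (\ref{DL}), $\sigma_iS|_w=S|_{s_iw}$. The vector $S|_{w_0}$ is a multiple of $\delta_{w_0}$.

\begin{Lemma}\label{Y}
There is a unique series $Y_w=S|_w+O(z)$ over $\mathbb Q(q,\hbar,u)$ with
\begin{equation}\label{zeq}
T_{z_r}Y_w=\Big(\prod_{j\le r}\hbar^ju_{w(j)}\Big)M'_rY_w,\qquad1\le r<n .
\end{equation}
Every series solution of (\ref{zeq}) is $Y_w$ times a factor independent of $z$. The function
$$
F_w=\ee(\hbar^{-\rho}\zeta,\hbar^\rho u_w)\,\Phi_wY_w
$$
is invariant under the translations of both actions.
\end{Lemma}
\begin{proof}
If $vs_j<v$, then $R'_j(0)\delta_v=-\delta_{vs_j}$. Hence, at $z=0$, the vector $S|_w$ is an eigenvector of $M'_r$ with eigenvalue $\prod_{j\le r}\hbar^{-j}u_{w(j)}^{-1}$ when $w=w_0$. Applying the $\sigma_i$, which commute with $M'_r$, gives this for all $w$.

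Ratios of these eigenvalues are never nontrivial powers of $q$. So the equation for $T_{z_1}\cdots T_{z_{n-1}}$ has a unique solution $S|_w+O(z)$. It solves (\ref{zeq}) because the translations commute. Write another solution as $\sum_yc_yY_y$. Then $T_{z_r}c_y=c_y\prod_{j\le r}u_{w(j)}/u_{y(j)}$. This forces $c_y=0$ for $y\ne w$, and makes $c_w$ independent of $z$.

Equation (\ref{zeq}) says that $F_w$ is invariant under the primed translations. Uniqueness gives $\sigma_iF_w=F_{s_iw}$, so it remains to treat the unprimed translations for $w=w_0$. By Lemma \ref{commute}, each of them multiplies $F_{w_0}$ by a factor independent of $z$. We read it off from the component $v=w_0$ at $z=0$.

Each $R_i(x)$ in $M_r$ lowers the length by one with coefficient $(1-x)/(\hbar-x)$. So $M_r$ multiplies this component by
$$
\prod_{j>n-r}\frac{\hbar^j}{\zeta_j}\prod_{j\le r<l}\frac{1-u_j/u_l}{1-\hbar u_j/u_l}.
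$$
By (\ref{diag}), $\Phi_{w_0}S_{w_0}|_{w_0}=\prod_\alpha\varphi(qa^{-\alpha})/\varphi(q\hbar a^{-\alpha})$. Hence dividing $u_1,\dots,u_r$ by $q$ multiplies the component by the same expression. The factor is therefore $1$.
\end{proof}

The next lemma is Cherednik's correspondence \cite{Ch} in our normalization. Let $\chi f=\sum_v(-1)^{\ell(v)}f_v$ and $\Delta=\prod_\alpha(\hbar-a^\alpha)$.

\begin{Lemma}\label{CM}
We have $\chi Y_w=\Delta\,a^{-I(w)}V_w$.
\end{Lemma}
\begin{proof}
The element $\sum_v(-1)^{\ell(v)}h_v$ is multiplied by $-\hbar$ under each $h_i$, on either side. Thus $\chi R_i'(x)=\chi$ and $\chi R_i(x)=\frac{\hbar x-1}{\hbar-x}\chi$. The second identity and (\ref{diag}) prove the lemma at $z=0$, by descending induction from $w_0$. It remains to check the Macdonald equation.

Let $\chi_k$ be the part of $\chi$ with $v(n)=k$, so that $\chi\Gamma'=\sum_k\hbar^{k-n-1}u_k^{-1}\chi_k$. The matrix of the translation $\zeta_j\mapsto\zeta_j/q$ has the form $(R'\cdots R')\,\Gamma'\rho_j$, where $\rho_j=R'_{n-1}(\zeta_n/\zeta_j)\cdots R'_j(\zeta_{j+1}/\zeta_j)$. Therefore
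$$
D(\zeta,\hbar)\chi F_w=\sum_k\hbar^{k-n-1}u_k^{-1}\,\xi_kF_w,\qquad\xi_k=\sum_jA_j\,\chi_k\rho_j .
$$
It suffices to show that $\xi_k=\hbar^{n-k}\chi$.

Since $\chi_kR'_l=\chi_k$ for $l\le n-2$, we have $\xi_k(s_l\zeta)R'_l(z_l)=\xi_k(\zeta)$ for all $l$. The numerator of $A_j$ cancels the denominators of $\rho_j$. The poles at $\zeta_l=\zeta_{l+1}$ cancel between the terms $l$ and $l+1$, because $R'_l(1)=1$. By the covariance just noted, there is no pole at any $\zeta_j=\zeta_l$. So $\xi_k$ is a Laurent polynomial of degree zero that is regular at each $\zeta_j=0$. Hence it is constant, and by covariance it is a multiple of $\chi$.

Evaluate it on $\delta_{w_0}$ at $z=0$. Only $j=n+1-k$ contributes, and there $A_j=\hbar^{j-1}=\hbar^{n-k}$.
\end{proof}

\subsection{The capping operator}

\begin{Proposition}\label{Lmirror}
The columns of $J$ are the $Y_w$, and
$$
L_{v,w}(q;a,z,\hbar)=(-\hbar)^{\ell(v)+\ell(w)}L_{v^{-1},w^{-1}}(q;z,a,\hbar^{-1}).
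$$
\end{Proposition}
\begin{proof}
The matrix $Y$ with columns $Y_w$ has both properties in Lemma \ref{cap}. For (a), consider the coefficient of $z^\beta$ and choose $r$ with $\beta_r>0$. Equation (\ref{zeq}) expresses it through lower coefficients by inverting $q^{\beta_r}$ minus an invertible matrix independent of $q$. This inverse is regular at $q=0$ and vanishes at $q=\infty$.

For (b), iterating (\ref{zeq}) gives $u_w^\mu Y_w(q^\mu\zeta)=M^{(\mu)}Y_w$, with a matrix $M^{(\mu)}$ over $\mathbb O$ independent of $w$. By Lemma \ref{CM}, $V^\mu=\Delta^{-1}\chi M^{(\mu)}Y$.

Choose $n!$ vectors $\mu$ for which the matrix $(u_w^\mu)$ is invertible, and let $\mathbf V$ have rows $V^\mu$. Then $\mathbf VY^{-1}$ and $\mathbf VJ^{-1}$ are invertible over $\mathbb O$. So $YJ^{-1}$ has entries in $\mathbb O$. By (a), its coefficients are regular at $q=0$, and it tends to $1$ as $q\to\infty$. Hence $Y=J$.

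Let $\overline J_w$ be a column of $\overline J$. By Lemma \ref{Y}, (\ref{mult}) and $\hbar=qt$, the function
$$
\ee(\zeta,u_w)\,\ee(\zeta,\hbar^\rho)\,\ee(u,\hbar^{-\rho})\,\overline J_w
$$
is invariant under all translations of both actions. Applying $\mathsf m$ to this statement for $w^{-1}$ shows that $\mathsf m\overline J_{w^{-1}}$ has the same property, with the same prefactor.

By Proposition \ref{graph} and (\ref{leg}), both vectors have entries in our field of series in $a,z$ over $\mathbb Q(q,\hbar)$. By Lemma \ref{Y} they are proportional, with a ratio independent of $z$. By symmetry the ratio is independent of $a$. By (\ref{diag}), the constant terms of their $w$-components are $(-\hbar)^{\ell(w)}$ and $1$. Thus $\overline J_w=(-\hbar)^{\ell(w)}\mathsf m\overline J_{w^{-1}}$. Now use (\ref{leg}) and Proposition \ref{Vmirror} at $q=1$.
\end{proof}

\section{3d mirror symmetry in every genus}

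\begin{Theorem}\label{main}
For every family, all line bundles $u_j,\zeta_j,\hbar$, and all $v_1,\dots,v_m\in\mathfrak S_n$,
$$
Z(S_{v_1},\dots,S_{v_m})=\prod_{i=1}^m(-\hbar|_{p_i})^{\ell(v_i)}\;Z^!(S_{v_1^{-1}},\dots,S_{v_m^{-1}}).
$$
The product of either side with $\Lambda_{-1}(\cN)\Lambda_{-1}(\cN^!)$ lies in $K_\bT(B)$. In particular, $Z$ is a rational function of the K\"ahler parameters.
\end{Theorem}

We first compare the vertex and edge factors of (\ref{graphsum}). Put $\theta_w=(-\hbar)^{\ell(w)}$.

\begin{Lemma}\label{factors}
We have
$$
Z^!_{w^{-1}}(C)=Z_w(C)\otimes\bigotimes_{x\in\Sigma}\theta_w|_x,\qquad
E_{ww'}=(\theta_w\otimes\theta_{w'})\,E^!_{w^{-1}w'^{-1}} .
$$
For $w=w'$, the product $\theta_w\otimes\theta_w$ is the tensor induction $(\hbar^2\sgn)^{\ell(w)}$.
\end{Lemma}
\begin{proof}
By Proposition \ref{Vmirror}, $\cG^!_{w^{-1}}(\wl)=\cG_w(\wl)$. The Deligne pairings in $Z_w$ agree with those in $Z^!_{w^{-1}}$ by symmetry of the pairing. Serre duality gives $\lambda(\hbar^!)=\lambda(\hbar(-\Sigma))$, and $\deg\hbar^!\equiv\deg\hbar+|\Sigma|$ modulo $2$. Hence $\epsilon^!=\epsilon\otimes\bigotimes_x(-\hbar|_x)$. This proves the first identity.

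At a node we have $\hbar^!=\sgn/\hbar$. Propositions \ref{Vmirror} and \ref{Lmirror} give
$$
\nu_y=(\hbar^2\sgn)^{\ell(y)}\nu^!_{y^{-1}},\qquad U_{y,w}=(-\hbar)^{\ell(w)-\ell(y)}U^!_{y^{-1},w^{-1}} .
$$
Substitute these in (\ref{edge1}) and (\ref{edge2}). The factors depending on $y$ cancel. What remains is $(-\hbar)^{\ell(w)+\ell(w')}$ in the first equation and $(-\hbar^2)^{\ell(w)}$ in the second. This is the character of $\theta_w\otimes\theta_{w'}$ on the two components. A virtual representation is determined by its character, so the second identity follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $Z$ and $Z^!$ in the form (\ref{graphsum}). The stack $B'$ is the same for both, and we invert all labels in the second sum. By Lemma \ref{factors}, the vertex factors for $Z^!$ are those for $Z$ times a factor $\theta_w$ at each marked point of $C'_w$.

At the two branches of a node in $N$, these factors turn $E^!$ into $E$. At $p_i$, Proposition \ref{Lmirror} gives
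$$
\theta_{w_i}L^!_{v_i^{-1},w_i^{-1}}=(-\hbar)^{-\ell(v_i)}L_{v_i,w_i}.
$$
So the two classes on $B'$ differ by $\prod_i(-\hbar|_{p_i})^{\ell(v_i)}$, which comes from $B$. This proves the identity.

By Lemma \ref{den} and properness, the coefficient of each monomial in $z$ in $\Lambda_{-1}(\cN)Z$ is a Laurent polynomial in $u$ and $\hbar$. Apply the last statement of Proposition \ref{graph} to finitely many choices of degrees whose half-spaces bound a polytope. It follows that only finitely many monomials in $a$ occur in $\Lambda_{-1}(\cN)Z$.

In the same way, only finitely many monomials in $z$ occur in $\Lambda_{-1}(\cN^!)Z^!$. By the identity just proved, $\Lambda_{-1}(\cN)\Lambda_{-1}(\cN^!)Z$ has finitely many monomials in both $a$ and $z$. So it lies in $K_\bT(B)$.
\end{proof}

For example, let $n=2$ and let $C=\mathbb P^1$ be unmarked, with all of $u_j,\zeta_j,\hbar$ trivial. The moduli spaces are $\mathbb P^{2d+1}$. Only $d=0$ contributes to $Z$, while every degree contributes to $Z^!$. The theorem becomes
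$$
\frac{1+\hbar}{(1-\hbar a)(\hbar-a)}=\sum_{d\ge0}(\hbar a)^d\big(1+\hbar^{-1}+\dots+\hbar^{-2d-1}\big).
$$

\section{Functional equations}

Theorem \ref{main} turns the evident symmetry of the count in the $u_j$ into a symmetry in the $\zeta_j$. The latter inverts a K\"ahler parameter, so it makes sense only because $Z$ is rational. Regard $Z$ as a tensor with one index $v_i$ for each marked point.

\begin{Corollary}
For every family and every $j$, we have the identity of rational functions
$$
Z(s_j\zeta)=\langle\hbar,z_j\rangle^{-1}\Big(\bigotimes_{i=1}^mR'_j(z_j|_{p_i})\Big)Z(\zeta).
$$
\end{Corollary}
\begin{proof}
Exchanging $u_j$ and $u_{j+1}$ does not change $\mathcal Q$. It multiplies $\mathcal K$ by $\langle\hbar/\wl,a_j\rangle$. By (\ref{DL}), it replaces the vector $(S_v)_v$ by $R_j(a_j)(S_v)_v$. Apply this to $Z^!$ and use Theorem \ref{main}. We have $\hbar^!/\wl=\hbar^{-1}$, and $\mathsf m$ takes $R_j(a_j)$ to $R'_j(z_j)$.
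\end{proof}

\end{document}
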